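# The Hydrodynamic Limit of Non-Convex Growth Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that monotone random growth has a deterministic hydrodynamic limit in every dimension, without convexity and without knowledge of the stationary states. The result covers the KPZ equation on $\mathbb R^d$ with a general Hamiltonian of quadratic growth, driven by noise that is white in time and smooth in space. It also covers all attractive lattice dynamics with local rules and bounded jumps, which answers a question left open by Rezakhanlou in 2001. The proof rests on a two-sided comparison with planar solutions and gives a polynomial rate. For coercive Hamiltonians we also construct stationary solutions in all dimensions.

## 1. Introduction

This paper concerns the large-scale motion of an interface $h\colon\mathbb R_{\ge0}\times\mathbb R^d\to\mathbb R$ that grows according to
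$$(\partial_t-\tfrac12\Delta)h=H(\nabla h)+\xi. \tag{1.1}$$
Here $\xi$ is a Gaussian noise, white in time and smooth in space, and $H$ is any function whose derivative grows at most linearly. We show that there is a deterministic $\bar H$ such that $\varepsilon h(t/\varepsilon,x/\varepsilon)$ converges to the viscosity solution of
$$\partial_t\bar h=\bar H(\nabla\bar h),\qquad \bar h(0)=g, \tag{1.2}$$
when the rescaled initial profile converges uniformly to a Lipschitz function $g$. We prove the corresponding statement for attractive growth processes on $\mathbb Z^d$.

For $H(p)=\frac12|p|^2$, equation (1.1) is the model of Kardar, Parisi and Zhang [KPZ86]. Wolf [Wol91] considered general quadratic forms and predicted that indefinite ones lead to a different universality class. More generally, the class of a two-dimensional growth model should be determined by the signature of the Hessian of $\bar H$; see the survey [Ton18]. This picture presupposes that $\bar H$ exists.

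When the dynamics has a convex structure, existence follows from variational formulas and subadditivity [Sep00, Rez02, KV08]. That structure is lost as soon as a lattice interface may move both up and down. Rezakhanlou [Rez01] studied such models and proved the hydrodynamic limit for $d=1$. For $d\ge2$ he could only show that limit points solve (1.2) for some possibly random Hamiltonian. Full limits with non-convex $\bar H$ were later obtained for particular two-dimensional models whose stationary states are explicit [Zha18, Ler20, LT22]. To our knowledge the general case has remained open, even for the biased Glauber dynamics of lozenge tilings. Ergodicity alone is not enough, since non-convex Hamilton–Jacobi equations in ergodic media may fail to homogenise [Zil17].

Independence can sometimes replace convexity. Armstrong and Cardaliaguet [AC18] used it for positively homogeneous Hamiltonians. The works closest to ours are those of Garnier and Ziliotto [GZ23] on oriented percolation games and of Davini, Saona and Ziliotto [DSZ24] on the associated first-order equations. They combine concentration with approximate subadditivity, and Proposition 5.1 below borrows this mechanism. Their games have bounded payoffs and a finite speed of propagation. Equation (1.1) has neither: the noise is unbounded, $H$ is not Lipschitz, and for indefinite $H$ no coercivity restrains the slope.

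The tool we use instead comes from the work of Perkowski and Rosati [PR19] on the KPZ equation on the real line. They subtract a reference field from the solution and exponentiate the remainder, once with each sign. Both exponentials are controlled by linear equations that do not involve the unknown, and this gives quantitative upper and lower bounds on the whole space. Their aim, like that of the later works [ZZZ22, SZZ26], is well-posedness of a singular equation on bounded time intervals.

We apply their scheme to long times. Our reference field is a solution started from a plane. The Cole–Hopf transform is used only as an inequality, so $H$ need not be quadratic or convex. The resulting bounds confine the influence of the initial condition over a time $T$ to a distance polynomial in $T$, and this suffices for (1.2). The error is $O(\varepsilon^\gamma)$ for every $\gamma<1/16$ in the case of (1.1), and for every $\gamma<1/4$ on the lattice.

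As a second application of the two-sided bounds, we construct stationary solutions of (1.1) for coercive $H$ in all dimensions. For $H(p)=\frac12|p|^2$ and arbitrary noise strength, Dunlap [Dun20] obtained these for $d\le3$.

### 1.1. Structure

Section 2 collects facts on weights and viscosity solutions and isolates two estimates on planar solutions (Definition 2.3). Section 3 treats (1.1). The comparison result is Lemma 3.3, and it leads to well-posedness (Proposition 3.4), the hydrodynamic limit (Theorem 3.7) and stationary solutions (Theorem 3.8). Section 4 treats lattice models (Theorem 4.5). Both limit theorems rely on a general result, Theorem 5.2, whose proof uses only Section 2. A gradient estimate is deferred to the appendix.

**Remark 1.1.** Independence in time is essential to our argument, which says nothing about static environments. The lattice rules and constraints are assumed to have finite range. We do not expect the rates to be sharp.

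## 2. Preliminaries

### 2.1. Weights

We write $\langle x\rangle=1+|x|$, $P_t=e^{t\Delta/2}$, and $\|\cdot\|_n$ for the $L^n$ norm of a random variable. A family of random variables $M\ge1$ is *tame* if each moment is bounded uniformly over the family. Constants may depend on the model, on a fixed compact set of slopes, and on the exponents $\kappa$ and $n$. They never depend on the time horizon $T\ge1$. We will use the elementary bound
$$ar^\kappa-r\le a^{1/(1-\kappa)},\qquad a,r\ge0,\quad \kappa\in(0,1). \tag{2.1}$$

**Lemma 2.1.** *Let $X_{k,z}$, for integers $0\le k\le T$ and $z\in\mathbb Z^d$, be a tame family. Then for every $\kappa>0$ the variable $1+\sup_{k,z}X_{k,z}(T\langle z\rangle)^{-\kappa}$ is tame.*

*Proof.* Bound the $n$-th power of the supremum by the sum of the $n$-th powers, with $n\kappa>d+1$. ∎

### 2.2. Viscosity Solutions

Let $K\subset\mathbb R^d$ be compact and convex, let $\bar H\in C(K)$, and put $V=\max_K|\bar H|$. Extend $\bar H$ to a bounded uniformly continuous function. For Lipschitz $g$ with $\nabla g\in K$, equation (1.2) has a unique uniformly continuous viscosity solution, and the comparison principle holds in this class [Ish84, CIL92].

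Comparison with translates and with $g\pm Vt$ shows that $\nabla\bar h\in K$ and $|\partial_t\bar h|\le V$ almost everywhere. In particular $\bar h$ does not depend on the extension. The following regularisation is classical, and its use for error estimates goes back to the method of [CL84].

**Lemma 2.2.** *For every $D>0$ there is a function $u$ with $\nabla u\in K$ and $\bar h-CD\le u\le\bar h$, where $C$ depends only on $K$ and $V$, that has the following property. For each $(t,x)$ there are $p\in K$ and $q\ge\bar H(p)$ such that for all $(t',y)$*
$$u(t',y)\le u(t,x)+q(t'-t)+p\cdot(y-x)+\frac{|t'-t|^2+|y-x|^2}{2D}. \tag{2.2}$$

*Proof.* Set $\bar h(t)=g+Vt$ for $t<0$ and define
$$u(t,x)=\min_{s,z}\Big\{\bar h(s,z)+\frac{|t-s|^2+|x-z|^2}{2D}\Big\}.$$
The first two properties follow from the Lipschitz bounds on $\bar h$. If $(s,z)$ is a minimiser, then (2.2) holds with $(q,p)=(t-s,x-z)/D$. Moreover, a smooth function with gradient $(q,p)$ touches $\bar h$ from below at $(s,z)$, so $p\in K$. If $s>0$, then $q\ge\bar H(p)$ by the supersolution property. If $s\le0$, the left time derivative gives $q\ge V\ge\bar H(p)$. ∎

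### 2.3. Planar Solutions

By a *growth model* we mean a random class of functions $h\colon[s,\infty)\times\mathbb R^d\to\mathbb R$, $s\ge0$, called solutions, that is closed under restriction to later times. For $p\in K$ and $s\ge0$ it contains a *planar solution* $h^p_s$ with $|h^p_s(s,x)-p\cdot x|\le C$. Put $\Lambda=1+2\max_{p\in K}|p|$.

**Definition 2.3.** *A growth model is* regular of order $A\ge1$ on $K$ *if there are deterministic numbers $m_p(t)$, bounded on $K\times[0,1]$, with the following property. For every $\kappa>0$ there is a tame family $M=M(T,s,p)$ such that, writing $\theta(x)=M(T\langle x\rangle)^\kappa$, almost surely for all $t\in[0,T]$ and $x\in\mathbb R^d$*
$$|h^p_s(s+t,x)-p\cdot x-m_p(t)|\le\theta(x)\sqrt T, \tag{F}$$
*and, for every solution $h$ and both signs,*
$$\pm(h-h^p_s)(s+t,x)\le1+\sup_y\Big\{\pm\big(h(s,y)-p\cdot y\big)-\Lambda\big(|y-x|-\theta(x)T^A\big)_+\Big\}. \tag{C}$$

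Thus (F) bounds the fluctuations of planar solutions, while (C) compares an arbitrary solution with them.

## 3. The KPZ Equation with a General Hamiltonian

**Assumption 3.1.** *There is $\lambda\ge1$ such that for all $p,p'\in\mathbb R^d$*
$$|H(p)-H(p')|\le\lambda(1+|p|+|p'|)|p-p'|.$$
*The noise is $\xi=\partial_tW$, where $W(t,x)=\int_0^t\int\rho(x-y)\zeta(ds,dy)$, $\rho\in C_c^\infty(\mathbb R^d)$, and $\zeta$ is a space-time white noise.*

**Definition 3.2.** *A solution of (1.1) on $[s,\infty)$ is a continuous function $h$, of at most linear growth in $x$ locally uniformly in $t$, such that for $t>s$ the function $h-W$ is $C^{1,2}$ and*
$$\partial_t(h-W)=\tfrac12\Delta h+H(\nabla h).$$

### 3.1. Comparison

If $h$ and $h'$ are solutions, then both $v=h-h'$ and $v=h'-h$ satisfy
$$\partial_tv\le\tfrac12\Delta v+\lambda(1+2|\nabla h'|)|\nabla v|+\lambda|\nabla v|^2. \tag{3.1}$$
The last term disappears under the Cole–Hopf transform, and the remaining coefficient involves only the reference solution $h'$. This is the scheme of the a priori estimate in [PR19]. The weights below increase with time, an idea taken from [HL18].

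**Lemma 3.3.** *Let $B\ge0$, $\Lambda\ge1$, $x\in\mathbb R^d$, and let $O$ be $\mathbb R^d$ or an open ball centred at $x$. Let $v$ be continuous on $[0,T]\times\bar O$, of at most linear growth, and $C^{1,2}$ on $(0,T]\times O$ with*
$$\partial_tv\le\tfrac12\Delta v+b|\nabla v|+\lambda|\nabla v|^2,\qquad b(y)=B+\frac{|y-x|}{2T}.$$
*Put $R_0=2+T(d+2B+4\lambda\Lambda)$ and let $R\ge R_0$. Suppose that $v\le c+\Lambda(|y-x|-R)_+$ at $t=0$ and on $[0,T]\times\partial O$. Then for all $t\le T$*
$$v(t,x)\le c+e^{-(R-R_0)}.$$

*Proof.* We may take $c=0$. The function $z=e^{2\lambda v}$ satisfies
$$\partial_tz\le\tfrac12\Delta z+b|\nabla z|. \tag{3.2}$$
Let $\varrho(y)=(1+|y-x|^2)^{1/2}$ and, for $\mu>0$,
$$\psi_\mu(t,y)=\exp\Big(\mu(1+t/T)\varrho(y)+\mu t(d+2B+2\mu)\Big).$$
Since $|\nabla\varrho|\le1$, $\Delta\varrho\le d$ and $\varrho>|y-x|$, we have
$$\frac{\frac12\Delta\psi_\mu+b|\nabla\psi_\mu|}{\psi_\mu}\le\mu d+2\mu^2+2\mu B+\frac{\mu|y-x|}{T}<\frac{\partial_t\psi_\mu}{\psi_\mu}.$$
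So $\psi_\mu$ is a strict supersolution of (3.2). Sums of supersolutions are supersolutions, by the triangle inequality.

Take $\mu=2\lambda\Lambda$, and take $\mu'$ so large that $z/\psi_{\mu'}\to0$ at infinity. For $\alpha>0$ the strict supersolution
$$\bar z=1+e^{-\mu R}\psi_\mu+\alpha\psi_{\mu'}$$
dominates $z$ on the parabolic boundary and near infinity. The difference $z-\bar z$ cannot have a positive interior maximum, so $z\le\bar z$. Let $\alpha\to0$ and use $\psi_\mu(t,x)\le e^{\mu R_0}$. This gives $2\lambda v(t,x)\le\log(1+e^{-\mu(R-R_0)})$, which implies the claim. ∎

### 3.2. Existence and Uniqueness

Fix $\kappa\in(0,1/100]$. By Kolmogorov's criterion, stationarity of the noise and Lemma 2.1, there is a tame $N$ such that
$$\max_{|j|\le3}|\partial^j_xW(t,x)-\partial^j_xW(s,x)|\le N(T\langle x\rangle)^\kappa|t-s|^{1/3} \tag{3.3}$$
for all $x$ and all $s,t\in[0,T]$ with $|t-s|\le1$. The next result is deterministic.

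**Proposition 3.4.** *Let $W(0)=0$, let $W$ satisfy (3.3), and let $h_0$ be $L$-Lipschitz. Then (1.1) has a unique solution on $[0,T]$ with $h(0)=h_0$. With $G(x)=N^4T^3(T\langle x\rangle)^{27\kappa}$, it satisfies for $|t-s|\le1$*
$$|\nabla h(t,x)|\lesssim_LG(x),\qquad|h(t,x)-h(s,x)|\lesssim_LG(x)^2|t-s|^{1/3}. \tag{3.4}$$

*Proof.* *Step 1.* Let $\chi$ be smooth, equal to $1$ on $B_1$ and supported in $B_2$. For dyadic $r\ge1$, let $h^r$ be the solution with noise $\chi(\cdot/r)W$ given by Lemma A.1. Then
$$|\nabla h^r|\le G_r:=C(NT)^3(Tr)^{3\kappa}.$$
On $\bar B_r$ the noises of $h^r$ and $h^{2r}$ agree. Hence, by the same lemma, $v=h^{2r}-h^r$ and the spatial $\frac12$-Hölder seminorm of $\nabla v$ are bounded there by $CTG_{2r}^2$.

Let $r\ge r_0:=C'(NT)^8$. If $C'$ is large, then $TG_{2r}^2$ is an arbitrarily small fraction of $r$. For $x\in B_{r/2}$ we apply Lemma 3.3 to $\pm v$, with $O=B_{r/2}(x)$, $B=\lambda(1+2G_r)$, $\Lambda=1$, $c=0$ and $R=r/4$. The boundary condition holds because $v(0)=0$ and $|v|\le r/4$, and we have $R_0\le r/8$. Therefore $|v|\le e^{-r/8}$ on $B_{r/2}$. Interpolation with the Hölder bound gives $|\nabla v|\lesssim e^{-r/30}$ on $B_{r/4}$.

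*Step 2.* It follows that $h^r$ converges locally uniformly, together with its gradient, to a distributional solution $h$. By interior parabolic regularity, $h-W$ is $C^{1,2}$ for $t>0$.

Given $x$, let $r$ be the least dyadic number above $r_0+4|x|$. Summing the bounds of Step 1 gives
$$|\nabla h(t,x)|\le G_r+C\lesssim G(x),\qquad|h(t,x)-h_0(x)|\lesssim TG(x)^2.$$
Since $54\kappa<1$, the function $h$ grows at most linearly. The second bound in (3.4) follows from the first and from Duhamel's formula
$$h(t)=P_{t-s}h(s)+W(t)-W(s)+\int_s^tP_{t-\tau}\Big[H(\nabla h(\tau))+\tfrac12\Delta\big(W(\tau)-W(s)\big)\Big]d\tau.$$

*Step 3.* Compare any other solution with $h$ by means of (3.1), taking $h$ as the reference. As $G$ is sublinear, Lemma 3.3 applies on $\mathbb R^d$ with some finite $B$ and with $c=0$. Letting $R\to\infty$ proves uniqueness. ∎

### 3.3. The Hydrodynamic Limit

Let $K$ be a closed ball and let $h^p_s$ be the solution started from $p\cdot x$ at time $s$. By uniqueness, $h^p_s(s+t,x)-p\cdot x$ is stationary in $x$ and its law does not depend on $s$. So it suffices to consider $s=0$, and we write $h^p=h^p_0$. Set $m_p(t)=\mathbb E h^p(t,0)$. By (3.4) this is finite, and bounded on $K\times[0,1]$.

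**Lemma 3.5.** *Estimate (C) holds with $A=4$.*

*Proof.* Use (3.1) with $h'=h^p$. By (3.4), Lemma 3.3 applies with
$$B=\sup_y\Big\{CG(y)-\frac{|y-x|}{2T}\Big\}.$$
We have $G(y)\le G(x)+N^4T^{3+27\kappa}|y-x|^{27\kappa}$, so (2.1) gives $B\lesssim N^6T^3(T\langle x\rangle)^{C\kappa}$. Since $\kappa$ is arbitrarily small, we obtain $R_0\le\theta(x)T^4$ for a tame $M$. Now take $R=\theta(x)T^4$, and let $c$ be the supremum in (C). ∎

**Lemma 3.6.** *Estimate (F) holds.*

*Proof.* *Step 1.* Let $f\in C_c^\infty(\mathbb R_{>0}\times\mathbb R^d)$, and let $\tilde h$ be the planar solution driven by $\zeta+f$. The functions
$$\pm(\tilde h-h^p)-\int_0^t\|\rho*f(\tau)\|_\infty\,d\tau$$
satisfy (3.1) and vanish at $t=0$. Lemma 3.3 with $R\to\infty$ yields
$$|\tilde h(t,x)-h^p(t,x)|\le\|\rho\|_{L^2}\sqrt t\,\|f\|_{L^2}.$$

Expand $\zeta$ in an orthonormal basis consisting of such functions $f$. Conditionally on all but the first $k$ coefficients, $h^p(t,x)$ is a Lipschitz function of a standard Gaussian vector, with constant $\|\rho\|_{L^2}\sqrt t$. We apply Gaussian concentration and let $k\to\infty$, using the zero-one law. For $t\le T$ and all $n$ this gives
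$$\|h^p(t,x)-p\cdot x-m_p(t)\|_n\lesssim\sqrt T.$$

*Step 2.* Consider a cell $([k,k+1]\cap[0,T])\times[0,1]^d$ and a net in it of mesh $T^{-30}$. By (3.4), replacing a point by the nearest net point changes $h^p-p\cdot x$ by at most a tame variable, and changes $m_p$ by at most a constant. The net has $O(T^{30(d+1)})$ points. So the supremum of $|h^p-p\cdot x-m_p|$ over the cell has $L^n$ norm $O(T^{1/2+30(d+1)/n})$. As $n$ is arbitrary, all its norms are $O(T^{1/2+\kappa})$. Stationarity in $x$ and Lemma 2.1 complete the proof. ∎

**Theorem 3.7.** *Under Assumption 3.1 there is a deterministic, locally Hölder continuous function $\bar H\colon\mathbb R^d\to\mathbb R$ with the following property. Let $\gamma<1/16$ and $a,L,t_0>0$. Almost surely, for all sufficiently small $\varepsilon$, every $L$-Lipschitz $g$ and every solution $h$ of (1.1) satisfy*
$$|\varepsilon h(t/\varepsilon,x/\varepsilon)-\bar h(t,x)|\le\sup_y|\varepsilon h(0,y/\varepsilon)-g(y)|+\varepsilon^\gamma\langle x\rangle^a$$
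*for all $t\le t_0$ and $x\in\mathbb R^d$, where $\bar h$ solves (1.2).*

*If $H(p)=p\cdot Qp$ for a symmetric matrix $Q$ of any signature, then $\bar H(p)=\bar H(0)+p\cdot Qp$.*

*Proof.* By Lemmata 3.5 and 3.6 the model is regular of order $4$ on every ball. Proposition 5.1 and Theorem 5.2 give the first statement, with $\bar H(p)=\lim_{t\to\infty}m_p(t)/t$.

For the second, put $c=2Qp$. A direct computation shows that
$$h^p(t,y-ct)-p\cdot(y-ct)-t\,p\cdot Qp$$
solves (1.1) with initial condition $0$ and with $W$ replaced by $\int_0^t\int\rho(y-c\tau-y')\zeta(d\tau,dy')$. This field has the same law as $W$. Hence $m_p(t)=m_0(t)+t\,p\cdot Qp$. ∎

### 3.4. Stationary Solutions

As in [Dun20], we average in time and start from an $L^2$ bound on the gradient. We obtain compactness from two Cole–Hopf transforms with different exponents, which works in every dimension.

**Theorem 3.8.** *Suppose in addition that $H(p)\ge c|p|^2-C$ for some $c>0$. Let $p\in\mathbb R^d$. On some probability space there are a two-sided noise $W$ and a function $h$ on $\mathbb R\times\mathbb R^d$ such that:*

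1. *$h-W$ is $C^{1,2}$ and $\partial_t(h-W)=\frac12\Delta h+H(\nabla h)$ everywhere.*
2. *$(\nabla h,\xi)$ is stationary in space and time, with $\mathbb E\nabla h=p$ and $\mathbb E|\nabla h|^2<\infty$.*
3. *For each $t$, the noise after time $t$ is independent of $(\nabla h,\xi)$ before time $t$.*

*Proof.* *Step 1.* Testing (1.1) and taking expectations gives $m_p(t)=\int_0^t\mathbb EH(\nabla h^p(\tau,0))\,d\tau$. By Proposition 5.1 and coercivity, for $t\ge1$
$$\int_0^t\mathbb E|\nabla h^p(\tau,0)|^2\,d\tau\lesssim t.$$
Let $\tau_n$ be uniform on $[n,2n]$ and independent of $W$, and let $\varphi$ be a smooth probability density supported in $B_1$. Define
$$h_n(t)=h^p(\tau_n+t)-\int\varphi\,h^p(\tau_n),\qquad W_n(t)=W(\tau_n+t)-W(\tau_n).$$
On each cylinder $Q_r=[-r,r]\times B_r$ with $r\ge1$, the quantity $\mathbb E\int_{Q_r}|\nabla h_n|^2$ is bounded uniformly in $n\ge r$. Testing the equation with $\varphi$ then bounds $\mathbb E\sup_{|t|\le r}|\int\varphi h_n(t)|$. By Poincaré's inequality, $\mathbb E\int_{Q_r}|h_n|$ is bounded as well.

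*Step 2.* Fix a bound on $\|h_n\|_{L^1(Q_{8r})}$ and on the $C_t^{1/3}C_x^3$ norm of $W_n$ in $Q_{8r}$. In this step all constants may depend on these bounds. The function $w=h_n-W_n$ satisfies in $Q_{8r}$
$$\tfrac c2|\nabla w|^2-\alpha\le(\partial_t-\tfrac12\Delta)w\le4\lambda|\nabla w|^2+\alpha$$
for some constant $\alpha$. Hence $w+\alpha t$ and $z_1=e^{c(w+\alpha t)}$ are supersolutions of the heat equation, and $z_2=e^{8\lambda(w-\alpha t)}$ is a subsolution.

We use the local maximum principle, which holds for every positive exponent, and the weak Harnack inequality [Lie96, Chapter VI]. The former bounds $w$ from below on $Q_{4r}$. The $L^1$ bound provides a point of $[5r,6r]\times B_r$ at which $w\le C$, so the latter bounds $z_1$ in $L^1(Q_{4r})$. This bounds $z_2$ in $L^{c/(8\lambda)}(Q_{4r})$, and therefore in $L^\infty(Q_{2r})$.

Thus $w$ is bounded on $Q_{2r}$. The interior estimates for bounded solutions of equations with quadratic gradient growth [LSU68, Chapter V] now bound $w$ and $\nabla w$ in a Hölder space on $Q_r$.

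*Step 3.* Consequently $(h_n,\nabla h_n,W_n)$ is tight for locally uniform convergence. Any limit point solves the equation in distributions, and so classically by interior regularity. Stationarity in space and property 3 pass to the limit. Stationarity in time holds because the laws of $\tau_n$ and $\tau_n+t$ become close in total variation. Finally, $\nabla h_n(0,0)$ has mean $p$ and is bounded in $L^2$. ∎

## 4. Growth on the Lattice

Let $\mathcal N\subset\mathbb Z^d\setminus\{0\}$ be finite, possibly empty, and let $\nu\colon\mathcal N\to\mathbb Z$. The configurations and slopes are
$$\Gamma=\{h\colon\mathbb Z^d\to\mathbb Z:\ h(x+z)-h(x)\le\nu(z)\text{ for all }x\in\mathbb Z^d,\ z\in\mathcal N\},$$
$$S=\{p\in\mathbb R^d:\ p\cdot z\le\nu(z)\text{ for all }z\in\mathcal N\}.$$
We assume that $S$ is not empty. If $g$ is Lipschitz with $\nabla g\in S$, then $\lfloor g(\varepsilon\,\cdot)/\varepsilon\rfloor\in\Gamma$.

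Each site carries an independent Poisson clock of rate one. When the clock at $x$ rings, a rule $\phi\colon\Gamma\to\mathbb Z$ is drawn independently from a fixed law, and $h(x)$ is replaced by $\phi(h(x+\cdot))$.

**Assumption 4.1.** *There are constants $\ell,J\ge1$ such that every rule $\phi$ satisfies:*

1. *$\phi(h)$ depends only on the values $h(y)$ with $|y|\le\ell$.*
2. *$\phi$ is nondecreasing and $\phi(h+1)=\phi(h)+1$.*
3. *$|\phi(h)-h(0)|\le J$, and the updated configuration lies in $\Gamma$.*

**Example 4.2.** In the models of [Rez01], the height at a site attempts to move up or down by one at constant rates, and moves that leave $\Gamma$ are suppressed. Up to a time change, this corresponds to any mixture of the two rules
$$\phi_+(h)=\min\Big\{h(0)+1,\ \min_{z\in\mathcal N}[h(-z)+\nu(z)]\Big\},\qquad\phi_-(h)=\max\Big\{h(0)-1,\ \max_{z\in\mathcal N}[h(z)-\nu(z)]\Big\}.$$
Take $d=2$, with $\nu=1$ on $e_1,e_2,e_1+e_2$ and $\nu=0$ on their negatives. This gives the biased Glauber dynamics of lozenge tilings.

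All solutions are driven by the same clocks and rules. We extend them to $\mathbb R^d$ by $h(x)=h(\lfloor x\rfloor)$, and we let $h^p_s$ start from $\lfloor p\cdot x\rfloor$, $x\in\mathbb Z^d$, at time $s$.

We use the usual graphical construction. A *chain* from $x$ in $(s,s+T]$ consists of sites $x=x_0,\dots,x_j$ with $|x_i-x_{i-1}|\le\ell$ and times $s+T\ge t_1>\dots>t_j>s$, such that the clock at $x_{i-1}$ rings at time $t_i$. Let $R(s,T,x)$ be the largest distance from $x$ reached by a chain. The expected number of chains with $j$ steps is at most $(CT)^j/j!$. Hence
$$\mathbb P\big(R(s,T,x)>\ell j\big)\le e^{-j}\qquad\text{for }j\ge C'T. \tag{4.1}$$
The same count shows that the dynamics is well defined.

**Lemma 4.3.** *For any two solutions, $t\le T$ and $x\in\mathbb Z^d$,*
$$(h-h')(s+t,x)\le\max_{|y-x|\le R(s,T,x)}(h-h')(s,y). \tag{4.2}$$
*In particular (C) holds with $A=1$ on every compact convex $K\subset S$.*

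*Proof.* Let $h,h'\in\Gamma$ and $c=\max_{|y|\le\ell}(h-h')(y)$. The configuration $\min(h,h'+c)$ lies in $\Gamma$ and agrees with $h$ on $\{|y|\le\ell\}$. Therefore $\phi(h)\le\phi(h')+c$. Applying this to successive rings, backwards in time, gives (4.2). Estimate (C) follows from (4.1), (4.2) and Lemma 2.1. ∎

**Lemma 4.4.** *Estimate (F) holds with $m_p(t)=\mathbb Eh^p_0(t,0)$.*

*Proof.* We may take $s=0$, and we write $h=h^p_0$. Since $\lfloor p\cdot(x+y)\rfloor-\lfloor p\cdot x\rfloor-\lfloor p\cdot y\rfloor\in\{0,1\}$, translation invariance and (4.2) give
$$|\mathbb Eh(t,x)-p\cdot x-m_p(t)|\le1,\qquad x\in\mathbb Z^d.$$

Let $t\le T$ be an integer, and let $\mathcal F_k$ be generated by the rings and rules up to time $k$. For $k<t$, let $h'$ be obtained by resampling the rings and rules in $(k,k+1]$. The martingale differences of $h(t,x)$ are
$$\Delta_k=\mathbb E[h(t,x)-h'(t,x)\mid\mathcal F_{k+1}].$$
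Let $\Pi(y)$ count the original and the resampled rings at $y$ in $(k,k+1]$. Then $|h-h'|(k+1,y)\le J\Pi(y)$, and (4.2) gives
$$|h-h'|(t,x)\le J\max_{|y-x|\le R}\Pi(y),\qquad R=R(k+1,T,x).$$
The radius $R$ is independent of $\Pi$, so $\mathbb E|\Delta_k|^n\lesssim\mathbb E(2R+1)^d\lesssim T^d$. As $n$ is arbitrary, $\|\Delta_k\|_n\lesssim T^\kappa$ for all $n$ and $\kappa$. Burkholder's inequality now yields
$$\|h(t,x)-\mathbb Eh(t,x)\|_n\lesssim T^{1/2+\kappa}.$$

Between consecutive integer times, $h(\cdot,x)$ changes by at most $J$ times a Poisson variable. Moreover $m_p$ is $J$-Lipschitz and vanishes at $0$. Lemma 2.1 concludes the proof. ∎

**Theorem 4.5.** *Under Assumption 4.1 there is a deterministic Lipschitz function $\bar H\colon S\to\mathbb R$ such that almost surely the following holds. Let $g$ be Lipschitz with $\nabla g\in S$, and let $h^\varepsilon$ be solutions with $\varepsilon h^\varepsilon(0,\cdot/\varepsilon)\to g$ locally uniformly. Then*
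$$\varepsilon h^\varepsilon(t/\varepsilon,x/\varepsilon)\longrightarrow\bar h(t,x)$$
*locally uniformly in $(t,x)$, where $\bar h$ solves (1.2). If the initial error is $O(\varepsilon)$ uniformly in space, then the error on compact sets is $O(\varepsilon^\gamma)$ for every $\gamma<1/4$.*

*Proof.* By Lemmata 4.3 and 4.4 the model is regular of order $1$ on each nonempty set $S\cap\bar B_n$. Proposition 5.1 defines $\bar H$, and Theorem 5.2 gives the last statement. From (4.1) and (4.2) we have $|m_p(T)-m_{p'}(T)|\lesssim|p-p'|T+1$, so $\bar H$ is Lipschitz.

By (4.1) and the Borel–Cantelli lemma, almost surely $R(0,T,x)\le CT$ for all large integers $T$ and all $|x|\le T$. Use (4.2) to compare $h^\varepsilon$ with the solution started from $\lfloor g(\varepsilon\,\cdot)/\varepsilon\rfloor$. After rescaling, their difference on a compact set is bounded by their initial difference on a larger compact set, and this tends to zero. ∎

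## 5. From Planar Solutions to the Hydrodynamic Limit

Throughout this section we consider a growth model that is regular of order $A$ on $K$.

### 5.1. The Effective Hamiltonian

By (F), a planar solution is still close to a plane at time $s$. By (C), we may restart it from that plane at little cost. The mean height is therefore almost additive in time, as in [GZ23].

**Proposition 5.1.** *The limit $\bar H(p)=\lim_{t\to\infty}m_p(t)/t$ exists. For every $\kappa>0$, $T\ge1$, $t\le T$ and $p,p'\in K$,*
$$|m_p(t)-t\bar H(p)|\lesssim T^{1/2+\kappa}, \tag{5.1}$$
$$T|\bar H(p)-\bar H(p')|\lesssim|p-p'|T^{A+\kappa}+T^{1/2+\kappa}. \tag{5.2}$$
*In particular $\bar H$ is Hölder continuous on $K$.*

*Proof.* Let $s+t\le T$. By Markov's inequality there is a realisation on which $M(T,0,p)$ and $M(T,s,p)$ are bounded by a deterministic constant. On it, apply (C) at $x=0$ with $h=h^p_0$, and estimate all three planar terms by (F). With $R=CT^{A+\kappa}$ we obtain
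$$|m_p(s+t)-m_p(s)-m_p(t)|\le CT^{1/2+\kappa}+\sup_y\big\{CT^{1/2+\kappa}\langle y\rangle^\kappa-(|y|-R)_+\big\}.$$
We have $\langle y\rangle^\kappa\le\langle R\rangle^\kappa+(|y|-R)_+^\kappa$. So by (2.1), after renaming $\kappa$, the right-hand side is $O(T^{1/2+\kappa})$.

Take $\kappa<1/2$ and $s=t=2^j$. Then $2^{-j}m_p(2^j)$ converges to a limit $\bar H(p)$, which is bounded on $K$, and (5.1) holds for $t=T=2^j$. For $t\in[2^j,2^{j+1})$, write $t=2^j+t'$ and use almost additivity. Iterating and summing a geometric series proves (5.1).

Next apply (C) with $s=0$ and $h=h^{p'}_0$. Since $|p-p'|\le\Lambda$, the supremum is at most $|p-p'|R+C$. By (F),
$$|m_p(T)-m_{p'}(T)|\lesssim|p-p'|T^{A+\kappa}+T^{1/2+\kappa},$$
which gives (5.2). Optimising over $T$ gives Hölder continuity. ∎

### 5.2. A Limit Theorem

**Theorem 5.2.** *Let $\gamma<1/(4A)$ and $a,t_0>0$. Almost surely, for all sufficiently small $\varepsilon$, every $g$ with $\nabla g\in K$ and every solution $h$ on $[0,\infty)$ satisfy*
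$$|\varepsilon h(t/\varepsilon,x/\varepsilon)-\bar h(t,x)|\le\sup_y|\varepsilon h(0,y/\varepsilon)-g(y)|+\varepsilon^\gamma\langle x\rangle^a$$
*for all $t\le t_0$ and $x\in\mathbb R^d$.*

*Proof.* We prove the upper bound. The lower bound follows by the same argument applied to $-h$. Constants may depend on $t_0$.

*Step 1.* Fix a small $\kappa\in(0,1/4]$. For dyadic $T$, let $K_T$ be a $T^{-A}$-net of $K$ with $O(T^{Ad})$ points. By tameness and the Borel–Cantelli lemma, almost surely for all large dyadic $T$,
$$M(T,kT,p')\le T^\kappa\qquad\text{for all integers }0\le k\le T^{2A}\text{ and all }p'\in K_T.$$
For these parameters, (F) and (C) hold with $\theta(x)=T^{2\kappa}\langle x\rangle^\kappa$. The rest of the proof is deterministic.

Given a small $\varepsilon$, choose the dyadic $T$ with $T^{2A}\le1/\varepsilon<(2T)^{2A}$. Put $n=\lceil t_0/(\varepsilon T)\rceil\lesssim T^{2A-1}$. The function $U(t,x)=\bar h(\varepsilon t,\varepsilon x)/\varepsilon$ is again a viscosity solution with gradient in $K$. Let $u$ be its regularisation from Lemma 2.2 with $D=T^{2A-1/2}$. Set
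$$\delta=\sup_y|h(0,y)-U(0,y)|,\qquad\omega(y)=(T^{8A}+|y|)^{2\kappa},$$
and define
$$\beta_0=CD,\qquad\beta_{k+1}=(1+T^{-4A})\beta_k+CT^{1/2+4\kappa}.$$
For $k\le n$ and large $T$ we have $\beta_k\lesssim T^{2A-1/2+4\kappa}$, and so $\beta_k\le T^{4A}$. Since $\omega$ is $T^{-4A}$-Lipschitz, $\beta_k\omega$ is $1$-Lipschitz.

*Step 2.* We claim that for $k\le n$
$$h\le u+\delta+\beta_k\omega\qquad\text{on }[0,kT]\times\mathbb R^d. \tag{5.3}$$
This holds for $k=0$. Assume it for some $k<n$, put $s=kT$, and fix $t\in[0,T]$ and $x\in\mathbb R^d$. Let $(q,p)$ be given by Lemma 2.2 at the point $(s+t,x)$. Choose $p'\in K_T$ with $|p-p'|\le T^{-A}$, and write $\theta=\theta(x)$ and $R=\theta T^A$.

The function $y\mapsto u(s,y)+\beta_k\omega(y)-p'\cdot y$ is $\Lambda$-Lipschitz. Therefore (C) and the induction hypothesis give
$$h(s+t,x)\le h^{p'}_s(s+t,x)+1+\delta+\max_{|y-x|\le R}\big\{u(s,y)+\beta_k\omega(y)-p'\cdot y\big\}.$$
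We estimate the terms on the right. By (F), (5.1), (5.2) and $\bar H(p)\le q$,
$$h^{p'}_s(s+t,x)\le p'\cdot x+qt+C\theta\sqrt T.$$
For $|y-x|\le R$, inequality (2.2) and $T\le R$ give
$$u(s,y)-p'\cdot y\le u(s+t,x)-qt-p'\cdot x+|p-p'|R+\frac{R^2}{D},$$
and the last two terms are at most $\theta+\theta^2\sqrt T$. Finally, $R\le T^{A+1/2}(T^{8A}+|x|)^{1/4}$, so for the same $y$
$$\frac{\omega(y)}{\omega(x)}\le1+\frac{R}{T^{8A}+|x|}\le1+T^{-4A}.$$
Adding these bounds and using $\theta^2\le T^{4\kappa}\omega(x)$, we obtain
$$h(s+t,x)\le u(s+t,x)+\delta+\beta_{k+1}\omega(x).$$
This proves (5.3).

*Step 3.* We have $u\le U$ and $\omega(x/\varepsilon)\lesssim T^{16A\kappa}\langle x\rangle^{2\kappa}$. So (5.3) with $k=n$ yields, for $t\le t_0$,
$$\varepsilon h(t/\varepsilon,x/\varepsilon)-\bar h(t,x)\le\varepsilon\delta+CT^{-1/2+(4+16A)\kappa}\langle x\rangle^{2\kappa}.$$
Since $T^{-1/2}\asymp\varepsilon^{1/(4A)}$, the claim follows by choosing $\kappa$ small. ∎

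## Appendix A. A Gradient Estimate for Bounded Noise

**Lemma A.1.** *Let $h_0$ be $L$-Lipschitz and $W(0)=0$. Suppose that (3.3) holds with $\kappa=0$ and some $N\ge1$. Then (1.1) has a solution on $[0,T]$ with $h(0)=h_0$ and*
$$|\nabla h|\le G:=C_L(NT)^3.$$
*Moreover, $h(t)-W(t)-P_th_0$ and the spatial $\frac12$-Hölder seminorm of its gradient are bounded by $CTG^2$.*

*Proof.* Replace $H$ by $H\circ\pi$, where $\pi$ is the projection onto the ball of radius $G$. This function is globally Lipschitz and satisfies Assumption 3.1 with the same $\lambda$. Picard iteration in Duhamel's formula gives a solution with bounded gradient, which is classical for $t>0$. It remains to bound the gradient independently of the truncation.

Set $W(t)=0$ for $t<0$, let $\tau=(NT)^{-3}$, and define
$$\widetilde W(t)=\frac1\tau\int_{t-\tau}^tW(s)\,ds,\qquad Y=W-\widetilde W.$$
The spatial derivatives of $Y$ of order at most three are bounded by $N\tau^{1/3}=1/T$. Those of $\partial_t\widetilde W$ are bounded by $N\tau^{-2/3}=N^3T^2$. The function $w=h-Y$ solves
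$$\partial_tw=\tfrac12\Delta w+H\big(\pi(\nabla w+\nabla Y)\big)+\tfrac12\Delta Y+\partial_t\widetilde W.$$

Let $\sigma(t)=\sup_{s\le t}\|\nabla w(s)\|_\infty$. For $z\in\mathbb R^d$, the bounded function $v(t,x)=w(t,x+z)-w(t,x)$ satisfies
$$\partial_tv\le\tfrac12\Delta v+\mathrm{Lip}(H\circ\pi)|\nabla v|+C|z|\Big(\frac{1+\sigma(t)}{T}+N^3T^2\Big),$$
with $C$ independent of $G$. The maximum principle gives
$$\sigma(t)\le L+C\int_0^t\Big(\frac{1+\sigma(s)}{T}+N^3T^2\Big)ds.$$
By Grönwall's lemma, $\sigma(T)\lesssim_L(NT)^3$. So the truncation is inactive if $C_L$ is large.

Finally,
$$h(t)-W(t)-P_th_0=\int_0^tP_{t-s}\big[H(\nabla h(s))+\tfrac12\Delta W(s)\big]ds,$$
and the bracket is bounded by $CG^2$. The last assertion follows from the standard heat kernel estimates. ∎

## References

[AC18] S. Armstrong, P. Cardaliaguet. Stochastic homogenization of quasilinear Hamilton–Jacobi equations and geometric motions. *J. Eur. Math. Soc.* 20 (2018).

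[CIL92] M. G. Crandall, H. Ishii, P.-L. Lions. User's guide to viscosity solutions of second order partial differential equations. *Bull. Amer. Math. Soc.* 27 (1992).

[CL84] M. G. Crandall, P.-L. Lions. Two approximations of solutions of Hamilton–Jacobi equations. *Math. Comp.* 43 (1984).

[DSZ24] A. Davini, R. Saona, B. Ziliotto. Stochastic homogenization of HJ equations: a differential game approach. Preprint, 2024.

[Dun20] A. Dunlap. Existence of stationary stochastic Burgers evolutions on $\mathbb R^2$ and $\mathbb R^3$. *Nonlinearity* 33 (2020).

[GZ23] G. Garnier, B. Ziliotto. Percolation games. *Math. Oper. Res.* 48 (2023).

[HL18] M. Hairer, C. Labbé. Multiplicative stochastic heat equations on the whole space. *J. Eur. Math. Soc.* 20 (2018).

[Ish84] H. Ishii. Uniqueness of unbounded viscosity solution of Hamilton–Jacobi equations. *Indiana Univ. Math. J.* 33 (1984).

[KPZ86] M. Kardar, G. Parisi, Y.-C. Zhang. Dynamic scaling of growing interfaces. *Phys. Rev. Lett.* 56 (1986).

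[KV08] E. Kosygina, S. R. S. Varadhan. Homogenization of Hamilton–Jacobi–Bellman equations with respect to time-space shifts in a stationary ergodic medium. *Comm. Pure Appl. Math.* 61 (2008).

[Ler20] V. Lerouvillois. Hydrodynamic limit of a (2+1)-dimensional crystal growth model in the anisotropic KPZ class. *Electron. J. Probab.* 25 (2020).

[Lie96] G. M. Lieberman. *Second Order Parabolic Differential Equations.* World Scientific, 1996.

[LSU68] O. A. Ladyženskaja, V. A. Solonnikov, N. N. Ural'ceva. *Linear and Quasi-linear Equations of Parabolic Type.* Amer. Math. Soc., 1968.

[LT22] V. Lerouvillois, F. Toninelli. Hydrodynamic limit for a 2D interlaced particle process. *Ann. Appl. Probab.* 32 (2022).

[PR19] N. Perkowski, T. C. Rosati. The KPZ equation on the real line. *Electron. J. Probab.* 24 (2019).

[Rez01] F. Rezakhanlou. Continuum limit for some growth models II. *Ann. Probab.* 29 (2001).

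[Rez02] F. Rezakhanlou. Continuum limit for some growth models. *Stochastic Process. Appl.* 101 (2002).

[Sep00] T. Seppäläinen. Strong law of large numbers for the interface in ballistic deposition. *Ann. Inst. H. Poincaré Probab. Statist.* 36 (2000).

[SZZ26] H. Shen, R. Zhu, X. Zhu. Global well-posedness for generalized parabolic Anderson model on the whole plane. arXiv:2606.26681.

[Ton18] F. Toninelli. (2+1)-dimensional interface dynamics: mixing time, hydrodynamic limit and anisotropic KPZ growth. *Proc. ICM* 2018.

[Wol91] D. E. Wolf. Kinetic roughening of vicinal surfaces. *Phys. Rev. Lett.* 67 (1991).

[Zha18] X. Zhang. Domino shuffling height process and its hydrodynamic limit. Preprint, 2018.

[Zil17] B. Ziliotto. Stochastic homogenization of nonconvex Hamilton–Jacobi equations: a counterexample. *Comm. Pure Appl. Math.* 70 (2017).

[ZZZ22] X. Zhang, R. Zhu, X. Zhu. Singular HJB equations with applications to KPZ on the real line. *Probab. Theory Related Fields* 183 (2022).
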